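\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[Absence of three-particle bound states]{Absence of three-particle bound states for near-critical Ising and $\varphi^4$ models above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the nearest-neighbour Ising model and the lattice $\varphi^4$ model at any bare coupling, in every dimension $d\geq 5$, we prove that just above the critical temperature the odd spectrum below three times the mass is a single non-degenerate band. The direct correlation function decays at least at three times the mass, uniformly up to the critical point.
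\end{abstract}

\maketitle

\section{Main Result}

Let $\langle\,\cdot\,\rangle$ be the infinite volume limit, with free boundary conditions, of the probability measure proportional to
$$
\prod_{\{x,y\}} e^{\beta\sigma_x\sigma_y}\prod_x \nu(\dd\sigma_x)\,,
$$
where $\{x,y\}$ runs over the edges of $\Z^d$. Here either $\nu=\delta_1+\delta_{-1}$ (the Ising model), or $\nu(\dd\sigma)=e^{-\lambda\sigma^4-\mu\sigma^2}\dd\sigma$ with arbitrary $\lambda>0$ and $\mu\in\R$ (the $\varphi^4$ model). Put $G(x)=\langle\sigma_0\sigma_x\rangle$. The critical point $\beta_c$ is the supremum of those $\beta$ for which $G$ is summable; it is also the point where spontaneous magnetization sets in \cite{ABF}. For $\beta<\beta_c$ the mass
$$
m=-\lim_{n\to\infty} n^{-1}\ln G(n\be_1)
$$
is positive, and $m\to 0$ as $\beta\uparrow\beta_c$. We write $G^{-1}$ for the convolution inverse of $G$. Away from the origin, $-G^{-1}$ is the direct correlation function of Ornstein and Zernike.

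The particle content of the model is defined by reflection positivity. Let $\theta$ be the reflection $x_1\mapsto-x_1$. The polynomials in the spins with $x_1\geq0$, with the form $(F',F)=\langle\overline{\theta F'}\,F\rangle$, give rise to a Hilbert space $\cH$. For $y=(y_1,y_\perp)$ with $y_1\geq 0$, the translation $\tau_y$ acts on $\cH$ as $e^{-y_1H-iy_\perp\cdot P}$. Here $0\leq e^{-H}\leq 1$ is the transfer matrix, and the momentum $P$ takes values in $\T^{d-1}=(\R/2\pi\Z)^{d-1}$. Let $\cH_-$ be the subspace of vectors that are odd under $\sigma\mapsto-\sigma$.

\begin{theorem}\label{thm:main}
Let $d\geq5$. There are $\beta_0<\beta_c$ and $C<\infty$, depending only on $d$ and $\nu$, such that the following holds for all $\beta_0<\beta<\beta_c$.
\begin{enumerate}
\item[(a)] There are an open set $U\subset\T^{d-1}$ containing $0$ and a continuous function $E:U\to[m,3m)$ with $E(0)=m$, such that the restriction of $(H,P)$ to $1_{\{H<3m\}}\cH_-$ is unitarily equivalent to multiplication by $(E(\xi),\xi)$ on $L^2(U,\dd\xi)$.
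\item[(b)] $|G^{-1}(x)|\leq Ce^{-3m|x|_\infty}$ for all $x\in\Z^d$.
\end{enumerate}
\end{theorem}

Thus there is exactly one odd particle below the three-particle threshold $3m$. Part (a) concerns all of $\cH_-$, so it also excludes states that are invisible in the two-point function.

In the even sector, Lebowitz's inequality rules out spectrum in $(0,2m)$ \cite{Fel,Spe}. In the odd sector such upper bounds are dominated by the lightest particle, and do not exclude a second one. Glimm and Jaffe \cite{GJ1,GJ2} took up this problem in 1975, in their study of the approach to the critical point. They deduced the absence of three-particle bound states and of zeros of the propagator (CDD zeros) from postulates on the decay of $G^{-1}$ and on the sign of the six-point vertex function, $\Gamma^{(6)}\leq0$. To our knowledge this inequality is still a conjecture, and the absence of further odd particles continues to be used as an assumption; see, e.g., \cite{Bar}. Theorem~\ref{thm:main} proves the predicted spectrum in the critical region for all $d\geq5$.

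Apart from solvable cases, such as the planar Ising model, detailed results on the spectrum have come from expansions at high temperature or weak coupling; see \cite{MS,PL,BF}. Ornstein--Zernike theory \cite{CIV} applies to the Ising model at all $\beta<\beta_c$, but does not determine the gap above the first band. The Gaussian character of scaling limits \cite{Aiz,AD} and the near-critical bounds on $G$ in \cite{DP} are compatible with additional masses. Closest to our work are the lace expansions of Sakai \cite{Sak} and of Brydges, Helmuth and Holmes \cite{BHH}, which yield the critical asymptotics of $G$, and the near-critical analysis of self-avoiding walk and percolation by Liu and Slade \cite{LS}. These expansions need a small parameter, such as high dimension, long range or weak coupling. No small parameter is needed here.

Our proof starts from the walk representations of Aizenman \cite{Aiz} and of Brydges, Fr\"ohlich and Spencer \cite{BFS}, and from the recursion that generates the lace expansion \cite{BS}, in a form similar to the one in \cite{HH}. We do not iterate this recursion, but use it only to gain compactness. The theorem is thereby reduced to a uniqueness statement at $\beta_c$, which follows from a maximum principle.

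The argument gives no explicit value of $\beta_0$, and it does not prove $\Gamma^{(6)}\leq0$. Whether Theorem~\ref{thm:main} extends to all $\beta<\beta_c$, or to $d=3,4$, remains open.

\section{Proof of Theorem~\ref{thm:main}}

We always take $\beta_c/2\leq\beta\leq\beta_c$, and set $m=0$ at $\beta_c$. Constants $c,C>0$ do not depend on $\beta$. Complex momenta have the form $p=\epsilon\be_1+ik$ with $\epsilon\in\R$ and $k\in\T^d$, and $\hat G(p)=\sum_x e^{p\cdot x}G(x)$. We use the classical facts that $\hat G(0)\to\infty$ as $\beta\uparrow\beta_c$, and that
\begin{equation}\label{ir}
\hat G(ik)\leq C|k|^{-2}\,,\qquad G(x)\leq G(|x|_\infty\be_1)\leq C(1+|x|)^{2-d}
\end{equation}
for $\beta<\beta_c$ \cite{FSS,MMS,Sok}; see also \cite{FFS,AD}. The bounds on $G(x)$ extend to $\beta_c$ by monotone convergence. The spectral theorem for $H$ gives $G((n+n')\be_1)\leq e^{-mn}G(n'\be_1)$ for $n,n'\geq0$. Hence $G(x)\leq Ce^{-m|x|_\infty}$, and
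\begin{equation}\label{half}
e^{m|x_1|/2}G(x)\leq C(1+|x|)^{2-d}\,.
\end{equation}

\subsection*{The walk and its past}
A \emph{defect} $D$ is a local weakening of the model. For the Ising model it is a finite set of removed edges; the definition for $\varphi^4$ is given in the Appendix. The defects form a countable set, on which translations act. They carry a commutative and associative addition with neutral element $\emptyset$. Each $D$ defines a state $\langle\,\cdot\,\rangle_D$ and has a finite support $V(D)\subset\Z^d$, with $V(D+D')=V(D)\cup V(D')$.

To each of the $2d$ unit vectors $a$ belongs a defect $\Delta_a$ supported in $\{|z|\leq1\}$. We put
$$
Da=\tau_{-a}(D+\Delta_a)\,.
$$
This is the defect seen from the tip of a walk that has just made the step $a$. A walk is a word $\omega=a_1\cdots a_n$, of length $|\omega|=n\geq0$ and displacement $x(\omega)=\sum_i a_i$. We define $D\omega$ by iteration and write $[\omega]=\emptyset\omega$, so that
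\begin{equation}\label{shift}
D\omega=\tau_{-x(\omega)}D+[\omega]\,.
\end{equation}
For a unit vector $\be$, let $S_K=[\be\cdots\be]$ be the defect of the straight walk with $K$ steps. A function $v$ of the defect is called \emph{quasi-local} if, uniformly in $\beta$, it is bounded and
$$
|v(D+D')-v(D)|\leq C\sum_{z\in V(D')}G(z)^2\,.
$$
The next lemma, proved in the Appendix, contains what we need to know about the two models.

\begin{lemma}\label{lem:walk}
Let $F$ be an odd polynomial in the spins.
\begin{enumerate}
\item[(i)] $G(0)\geq c$, $G(x+a)\geq cG(x)$, and $\hat G(ik)\geq c$ for $\beta<\beta_c$. Moreover $0\leq\langle\sigma_0\sigma_y\rangle_D\leq G(y)$ and $|\langle\sigma_0\,\tau_yF\rangle_D|\leq C_FG(y)$.
\item[(ii)] There are quasi-local functions $w(\,\cdot\,,a)$ and $s_F$ such that
\begin{equation}\label{step}
\langle\sigma_0F\rangle_D=\sum_a w(D,a)\langle\sigma_0\,\tau_{-a}F\rangle_{Da}+s_F(D)\,,
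\end{equation}
with $s_F=0$ if $F$ does not depend on $\sigma_0$. With $s=s_{\sigma_0}$ we have $0\leq w(D,a)\leq Cs(D)$. Both $w(D,a)$ and $s(D)$ are left-continuous at $\beta_c$.
\item[(iii)] If $w(D,a)=0$, then $w(D+D',a)=0$. If the walk $\omega a$ visits each of its last two points only once, then $w([\omega],a)\geq c$.
\item[(iv)] $\sum_y\langle\sigma_0\sigma_y\rangle_{S_K}\geq c\,\hat G(0)$ for all $K$, $\be$ and $\beta<\beta_c$.
\item[(v)] There is a total set of vectors $\Phi\in\cH_-$, each of which satisfies $(\Phi,\,\cdot\,)=\langle\sigma_x\,\cdot\,\rangle_D$ for some $x$ and $D$.
\end{enumerate}
\end{lemma}

Define the weight of a walk by $\rho_D(\omega a)=\rho_D(\omega)w(D\omega,a)$, with weight $1$ for the empty walk, and write $\rho=\rho_\emptyset$. Iterating \eqref{step} with $F=\sigma_y$ gives $\sum_{x(\omega)=y}\rho_D(\omega)s(D\omega)\leq G(y)$. Since $w\leq Cs$, this implies the first of the bounds
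\begin{equation}\label{walks}
\sum_{x(\omega)=y}\rho_D(\omega)\leq CG(y)\,,\qquad
\sum_{x(\omega)=y,\ |\omega|\geq N}\rho_D(\omega)\leq C\min\{G(y),N^{-1}\}\,.
\end{equation}
For the second, cut $\omega$ in all possible ways, which gives $\sum_{x(\omega)=y}(|\omega|+1)\rho_D(\omega)\leq C\,G*G(y)\leq C$. Here we used that $G\in\ell^2$ for $d\geq5$.

On functions of the defect we define
\begin{align*}
L_pf(D)&=\sum_a e^{p\cdot a}w(D,a)f(Da)\,,\\
B_pf(D)&=\sum_{\zeta,a}\rho_D(\zeta)e^{p\cdot x(\zeta a)}\big(w(D\zeta,a)-w([\zeta],a)\big)f([\zeta a])\,,\\
A_pv(D)&=\sum_{\zeta}\rho_D(\zeta)e^{p\cdot x(\zeta)}\big(v(D\zeta)-v([\zeta])\big)\,,
\end{align*}
where $\zeta$ runs over all walks. Superscripts $\leq N$ and $>N$ will restrict the length of $\zeta$. Note that $B_pf$ and $A_pv$ vanish at $D=\emptyset$. For $|\epsilon|<m$ and bounded $f$ and $v$,
\begin{equation}\label{lace}
f=L_pf+v\quad\Longrightarrow\quad f=f(\emptyset)+B_pf+A_pv\,.
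\end{equation}
Indeed, the difference $\phi(\zeta)=f(D\zeta)-f([\zeta])$ satisfies
\begin{align*}
\phi(\zeta)-\sum_a e^{p\cdot a}w(D\zeta,a)\phi(\zeta a)&=\sum_a e^{p\cdot a}\big(w(D\zeta,a)-w([\zeta],a)\big)f([\zeta a])\\
&\quad+v(D\zeta)-v([\zeta])\,.
\end{align*}
Multiply by $\rho_D(\zeta)e^{p\cdot x(\zeta)}$ and sum over $\zeta$. All sums converge absolutely by \eqref{walks}, and the left side telescopes to $f(D)-f(\emptyset)$.

We combine the two equations in \eqref{lace} into one operator, acting on a function $f$ and a number $\gamma$:
$$
\cT_p(f,\gamma)=\big(f-B_pf-\gamma A_ps\,,\ f-L_pf-\gamma s\big)\,.
$$
For $|\epsilon|<m$ the function $g_F(D)=\sum_y e^{p\cdot y}\langle\sigma_0\,\tau_yF\rangle_D$ is bounded. By \eqref{step} it solves $g_F=L_pg_F+v_F$, where $v_F=\sum_y e^{p\cdot y}s_{\tau_yF}$ is a finite sum. In particular, $g=g_{\sigma_0}$ satisfies
\begin{equation}\label{Tg}
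\cT_p(g,1)=(\hat G(p),0)\,.
\end{equation}
Our aim is a lower bound on $\cT_p$ for all $\epsilon<3m$.

\subsection*{The a priori estimate}
For $\kappa\geq0$ and $\psi:\Z^d\to[0,\infty)$ put
$$
\psi\{D\}=\psi(0)+\sum_{z\in V(D)}e^{\kappa z_1^+}\psi(z)\,,\qquad z_1^+=\max\{z_1,0\}\,.
$$
For $2\leq r\leq\infty$, let $X_r$ be the Banach space with norm
$$
\|f\|_{X_r}=\inf\big\{\|\psi\|_{\ell^r}:\ |f(D)|\leq\psi\{D\}\text{ for all }D\big\}\,.
$$
These norms decrease with $r$ and are at most $\sup|f|$. The dependence on $\kappa$ is not displayed. Given $0\leq q\leq m$, we call $(\kappa,p)$ \emph{admissible} if
$$
0\leq\kappa\leq2q\,,\qquad|\epsilon-\kappa|\leq q\,.
$$
We also set $G_q=e^{q|x_1|}G$ and $\delta_N=\|e^{q|x_1|}\min\{G,N^{-1}\}\|_{\ell^2}$. The following bounds are proved in the Appendix.

\begin{lemma}\label{lem:bounds}
Suppose that $\|G_q\|_{\ell^2}\leq C$, that $(\kappa,p)$ is admissible, and that $v$ is quasi-local.
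\begin{enumerate}
\item[(i)] $L_p$ and $B_p$ have norm at most $C$ on $X_r$, and $\|A_pv\|_{X_2}\leq C$. Moreover
\begin{gather*}
\|B_p^{>N}f\|_{X_r}\leq C\delta_N\|f\|_{X_r}\,,\qquad\|A_p^{>N}v\|_{X_2}\leq C\delta_N\,,\\
\|B_p^{\leq N}f\|_{X_2}\leq C_N\max_{|\omega|\leq N+1}|f([\omega])|\,.
\end{gather*}
\item[(ii)] Let $q=m/2$ and $(r_0,r_1,r_2,r_3)=(2,3,6,\infty)$. For $j+l\leq3$, the termwise derivatives of $\cT_p$ of order $j$ in $(\epsilon,k)$ have norm at most $C$ as maps from $X_{r_l}\oplus\C$ to $X_{r_{j+l}}\oplus X_{r_{j+l}}$.
\item[(iii)] Let $\beta=\beta_c$ and $f\in X_2$. There are a strictly positive $\varphi\in\ell^2$, summable along every line parallel to an axis, and functions $0\leq\varphi_N\leq\varphi$ tending to $0$ pointwise, such that
$$
|B_p^{>N}f(D)|+|A_p^{>N}s(D)|\leq\sum_{z\in V(D)}\varphi_N(z)\,.
$$
\end{enumerate}
\end{lemma}

For $k\in\T^d$, define at $\beta=\beta_c$ (where $\kappa=0$)
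$$
\cS_k=\big\{(f,\gamma)\in X_2\oplus\C:\ \cT_{ik}(f,\gamma)=(f(\emptyset),0)\big\}\,.
$$
Now take $q=m/2$ or $q=m$, and assume that
\begin{equation}\label{H}
G_q\to G|_{\beta=\beta_c}\quad\text{in $\ell^2$, as $\beta\uparrow\beta_c$}\,.
\end{equation}
For $q=m/2$ this follows from \eqref{half} by dominated convergence. For $q=m$ it will be proved below. It implies $\lim_{N\to\infty}\limsup_{\beta\uparrow\beta_c}\delta_N=0$, and leads to the following compactness property.

\begin{lemma}\label{lem:compact}
Assume \eqref{H} and fix $r$. Let $\beta_n\uparrow\beta_c$, let $(\kappa_n,p_n)$ be admissible, and let $(f_n,\gamma_n)$ be bounded in $X_r\oplus\C$, with $\cT_{p_n}(f_n,\gamma_n)-(f_n(\emptyset),0)\to0$ in norm. Along a subsequence, $p_n\to ik$ and $(f_n,\gamma_n)$ converges pointwise to an element of $\cS_k$. If this element is zero, then $\|f_n\|_{X_r}+|\gamma_n|\to0$ along the subsequence.
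\end{lemma}

\begin{proof}
We have $\kappa_n\to0$ and $\operatorname{Re}p_n\to0$. By a diagonal argument we may assume that $p_n$, $\gamma_n$, $f_n$ and majorants $\psi_n$ of $f_n$ converge pointwise. The limit $f$ lies in $X_r$ by Fatou's lemma. At fixed $D$, the finite sums $L_{p_n}f_n$, $B_{p_n}^{\leq N}f_n$ and $A_{p_n}^{\leq N}s$ converge, and the remaining terms are $O(\delta_N)$. Hence $\cT_{ik}(f,\gamma)=(f(\emptyset),0)$, and in particular
$$
(1-B_{ik}^{>N})f=f(\emptyset)+\gamma A_{ik}s+B_{ik}^{\leq N}f\in X_2\,.
$$
For large $N$ the operator on the left is invertible on both $X_2$ and $X_r$, so $f\in X_2$. For $N$ large and fixed, the same identity before the limit gives
$$
\tfrac12\|f_n\|_{X_r}\leq C|\gamma_n|+C_N\max_{|\omega|\leq N+1}|f_n([\omega])|+o(1)\,.
$$
This proves the last statement.
\end{proof}

The central step is that a solution at the critical point is determined by its value on the empty defect.

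\begin{lemma}\label{lem:main}
If $(f,\gamma)\in\cS_k$ and $f(\emptyset)=0$, then $f=0$ and $\gamma=0$.
\end{lemma}

We postpone the proof. Under the assumption \eqref{H}, it follows that for each $r$, all $\beta$ close to $\beta_c$ and all admissible $(\kappa,p)$,
\begin{equation}\label{apriori}
\|f\|_{X_r}+|\gamma|\leq C\,\|\cT_p(f,\gamma)\|_{X_r\oplus X_r}\,.
\end{equation}
Otherwise there would be $\beta_n\uparrow\beta_c$ and normalized $(f_n,\gamma_n)$ with $\cT_{p_n}(f_n,\gamma_n)\to0$. Evaluating the first component at $\emptyset$ gives $f_n(\emptyset)\to0$. Lemma~\ref{lem:compact} then produces a non-zero element of $\cS_k$ with $f(\emptyset)=0$, contradicting Lemma~\ref{lem:main}.

\subsection*{From $q=m/2$ to $q=m$}
Let $q=\kappa=m/2$, $0\leq\epsilon<m$, and $\beta$ close to $\beta_c$. By \eqref{Tg} and \eqref{apriori}, $|\hat G(p)|\geq c$. Put $\Gamma(p)=1/\hat G(p)$ and $\chi=\Gamma g$, so that
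\begin{equation}\label{Tchi}
\cT_p(\chi,\Gamma)=(1,0)\,.
\end{equation}
At fixed $\beta$ and $\epsilon<m$ all sums converge exponentially. Thus the derivatives of $\chi$ are bounded functions of $D$, and \eqref{Tchi} may be differentiated term by term. By induction on $n\leq3$, the Leibniz rule, \eqref{apriori} and Lemma~\ref{lem:bounds}(ii) bound the derivatives of $(\chi,\Gamma)$ of order $n$ in $X_{r_n}\oplus\C$. In particular, $\Gamma$ is bounded in $C^3([0,m)\times\T^d)$, uniformly in $\beta$.

By lattice symmetry, $\Gamma(ik)=\Gamma(0)+\Gamma_2|k|^2+O(|k|^3)$. We have $\Gamma(0)\to0$ and, by \eqref{ir}, $\Gamma(ik)\geq c|k|^2$. Taking $k$ small but fixed shows that $\Gamma_2\geq c$ near $\beta_c$. Next, $\Gamma(\epsilon\be_1)>0$, and $\operatorname{Re}\Gamma(\epsilon\be_1+ik)$ is even in $k$. Therefore
$$
\operatorname{Re}\Gamma(\epsilon\be_1+ik)\geq(\Gamma_2-Cm-C|k|)|k|^2\,.
$$
For $k$ outside a fixed small ball we use $|\Gamma(\epsilon\be_1+ik)|\geq c|k|^2-Cm$ instead. Together these give
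\begin{equation}\label{tilted}
|\hat G(\epsilon\be_1+ik)|\leq C|k|^{-2}\qquad(0\leq\epsilon<m)\,.
\end{equation}
By Parseval's identity, \eqref{tilted} and the Lipschitz bound on $\Gamma$,
$$
\|e^{\epsilon x_1}G-G\|_{\ell^2}^2\leq C\int_{\T^d}\min\{|k|^{-4},m^2|k|^{-8}\}\,\dd k\,.
$$
Fatou's lemma extends this to $\epsilon=m$. The right side tends to zero with $m$, since $d\geq5$. By symmetry under $x_1\mapsto-x_1$, we obtain \eqref{H} for $q=m$.

\subsection*{Continuation up to $3m$}
From now on $q=m$. Fix $0\leq\kappa<2m$ and $\xi\in\T^{d-1}$, and let $p=(p_1,i\xi)$. By Lemma~\ref{lem:bounds}(i), $\cT_p$ is analytic in $p_1$ in the strip $|\operatorname{Re}p_1-\kappa|<m$, and jointly norm continuous in $(p_1,\xi)$. This strip meets the strip $|\operatorname{Re}p_1|<m$. In the latter we define
$$
b_F=\Gamma\,g_F(\emptyset)\,,\qquad g_F^\perp=g_F-g_F(\emptyset)\chi\,.
$$
From \eqref{lace} and \eqref{Tchi} we get
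\begin{equation}\label{TF}
\cT_p(g_F^\perp,-b_F)=(A_pv_F,v_F)\,.
\end{equation}

The solutions of \eqref{Tchi} and \eqref{TF} in $X_2\oplus\C$ continue analytically to the whole strip $|\operatorname{Re}p_1-\kappa|<m$. To see this, write either equation as $\cT u=b$. Suppose it has an analytic solution near a point at distance $\delta$ from the boundary of the strip. By \eqref{apriori} and Cauchy's estimates for $\cT$ and $b$, the Taylor coefficients of $u$ obey
$$
\|u_n\|\leq C\delta^{-n}+C\sum_{j=1}^n\delta^{-j}\|u_{n-j}\|\,.
$$
The Taylor series therefore converges, and solves the equation, in a disc of radius $c\delta$. Since solutions are unique, such discs can be patched together to cover the strip. The bound \eqref{apriori} also shows that the solutions are uniformly bounded, and jointly continuous in $(p_1,\xi)$.

Varying $\kappa$, we conclude that $\Gamma$, $b_F$, $\chi(D)$ and $g_F^\perp(D)$ are analytic for $-m<\operatorname{Re}p_1<3m$, and that $|\Gamma|\leq C$ there. Shifting the contour in the Fourier integral for $G^{-1}$ gives $|G^{-1}(x)|\leq Ce^{-3mx_1}$. By lattice symmetry, this is part (b) of the theorem. We have also obtained the meromorphic continuation
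\begin{equation}\label{schur}
g_F(D)=\frac{\chi(D)\,b_F}{\Gamma}+g_F^\perp(D)\,.
\end{equation}

\subsection*{The spectrum}
Let $\Phi$ be $\sigma_0$ or a vector from Lemma~\ref{lem:walk}(v), and let $F$ be an odd polynomial in the spins with $x_1\geq0$. Since correlations are summable, the spectral measure of $P$ in the vector $F$ is absolutely continuous. The joint spectral measure of $(e^{-H},P)$ between $\Phi$ and $F$ can thus be written as $(2\pi)^{1-d}\varrho_\xi(\dd t)\,\dd\xi$. For $-m<\operatorname{Re}p_1<0$ and almost every $\xi$,
$$
\int_{[0,1]}\frac{\varrho_\xi(\dd t)}{1-te^{p_1}}=e^{p\cdot x}g_F(\tau_{-x}D)-\sum_{y_1<0}e^{p\cdot y}\langle\sigma_x\,\tau_yF\rangle_D\,.
$$
The last sum is analytic for $\operatorname{Re}p_1>-m$. By \eqref{schur} and Stieltjes inversion, the restriction of $\varrho_\xi$ to $(e^{-3m},1]$ consists of atoms at points $e^{-E}$ with $\Gamma(E,i\xi)=0$.

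Take first $\Phi=F=\sigma_0$. Then $\varrho_\xi\geq0$. Its moments are continuous in $\xi$, so it is defined for every $\xi$, and it is supported in $[0,e^{-m}]$. We have
$$
\frac1{\Gamma(p_1,i\xi)}=\int\frac{1-t^2}{1+t^2-2t\cosh p_1}\,\varrho_\xi(\dd t)\,.
$$
The poles of this function in $(0,3m)$ are simple. Between two consecutive poles it would run from $-\infty$ to $+\infty$, and hence vanish somewhere. This is impossible, because $\Gamma$ is bounded. Consequently $\Gamma(\,\cdot\,,i\xi)$ has at most one zero $E(\xi)$ in $[0,3m)$. This zero is simple, and $E(\xi)\geq m$.

Let $U$ be the set of $\xi$ for which the zero exists. Since $\Gamma$ is continuous and changes sign at the zero, $U$ is open and $E$ is continuous. Since $G(n\be_1)\leq\int t^n\varrho_0(\dd t)$, we have $0\in U$ and $E(0)=m$. With $\Pi=1_{\{H<3m\}}$, the cyclic subspace generated by $\Pi\sigma_0$ is therefore of the form stated in (a).

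For general $\Phi$ and $F$, we take residues in \eqref{schur} and use $b_{\sigma_0}=1$. The atom of $\varrho_\xi$ at $e^{-E(\xi)}$ is $b_F(E(\xi),i\xi)$ times the corresponding atom for the pair $\Phi,\sigma_0$. As the vectors $\Phi$ are total, $1_U(P)\Pi F=\Pi F$, and
$$
1_J(P)\Pi F=b_F(E(P),iP)\,1_J(P)\Pi\sigma_0
$$
for every compact $J\subset U$. Hence $\Pi F$ lies in the cyclic subspace of $\Pi\sigma_0$. Odd polynomials are dense in $\cH_-$, so (a) follows. This proves Theorem~\ref{thm:main}, given Lemma~\ref{lem:main}.

\begin{remark}
The usual lace expansion is the Neumann series for $(1-B_p)^{-1}$. We have shown neither that this series converges nor that $1-B_p$ is invertible. This is why $\cT_p$ has two components: the first provides compactness, and the second provides the positivity needed for Lemma~\ref{lem:main}.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We work at $\beta_c$, write $L=L_0$, and use Lemma~\ref{lem:compact} only with $q=m/2$ and $\kappa=0$. Fix a unit vector $\be$, chosen so that $e^{ik\cdot\be}\neq1$ if $k\neq0$.

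For every $(f,\gamma)\in\cS_k$ there is a number $f_\infty$ such that
\begin{equation}\label{limit}
f(D+S_K)\to f_\infty\quad\text{as}\quad K\to\infty\ \text{ and }\sum_{z\in V(D)}\varphi(z)\to0\,,
\end{equation}
with $\varphi$ from Lemma~\ref{lem:bounds}(iii). To see this, use $f=f(\emptyset)+B_{ik}f+\gamma A_{ik}s$. All the sets $V(S_K)$ lie within distance one of a fixed line. By dominated convergence, the terms with $|\zeta|>N$ are thus small in this limit if $N$ is large. The finitely many other terms converge, to limits independent of the sequence of defects. This is because $w$ and $s$ are quasi-local, $G^2$ is summable, and $V(D)$ leaves every finite set. For the same reason $w(S_K,\be)$ has a limit $w_\infty$, which is positive by Lemma~\ref{lem:walk}(iii).

Apply Lemma~\ref{lem:compact} to $(g/\hat G(0),1/\hat G(0))$ at $p=0$. This gives $(h,0)\in\cS_0$ with
$$
Lh=h\,,\qquad0\leq h\leq1\,,\qquad h(\emptyset)=1\,,\qquad h_\infty>0\,,
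$$
the last by Lemma~\ref{lem:walk}(iv).

For $0<\alpha<1$, let $\E_\alpha$ be the expectation over walks with probability $\alpha^{|\omega|}\rho(\omega)/Z_\alpha$. The normalization $Z_\alpha$ is finite by \eqref{walks}. We abbreviate $\E_\alpha f([\omega])$ to $\E_\alpha f$, and translate each walk so that it ends at the origin. Cutting the walk at a visit to $y$ and applying \eqref{walks} to its second part gives
\begin{equation}\label{visit}
\begin{aligned}
&\mathbb P_\alpha(\omega\text{ visits }y)\leq CG(y)\,,\\
&\mathbb P_\alpha(\omega\text{ visits $y$ more than $M$ steps before its end})\leq C/M\,.
\end{aligned}
\end{equation}
In particular $\E_\alpha|f|\leq C\|f\|_{X_2}$. Moreover,
\begin{equation}\label{abel}
\alpha\,\E_\alpha Lf=\E_\alpha f-f(\emptyset)/Z_\alpha\,.
\end{equation}
These averages yield the following maximum principle.

\begin{lemma}\label{lem:max}
If $(f,0)\in\cS_k$, then $|f([\omega])|\leq|f_\infty|\,h([\omega])/h_\infty$ for every walk $\omega$ with $\rho(\omega)>0$.
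\end{lemma}

By Lemma~\ref{lem:walk}(iii), $B_{ik}f$ involves only values $f([\omega])$ with $\rho(\omega)>0$. Lemma~\ref{lem:max} and the equation $f=f(\emptyset)+B_{ik}f$ therefore show that
\begin{equation}\label{zero}
(f,0)\in\cS_k\ \text{ and }\ f_\infty=0\quad\Longrightarrow\quad f=0\,.
\end{equation}

Suppose first that $k=0$, and let $(f,\gamma)\in\cS_0$ with $f(\emptyset)=0$. By \eqref{abel},
$$
\gamma\,\E_\alpha s=\E_\alpha(f-Lf)=(1-\alpha^{-1})\,\E_\alpha f\to0\qquad(\alpha\uparrow1)\,.
$$
On the other hand, $\E_\alpha s\geq c\,\E_\alpha L1\geq c(1-Z_\alpha^{-1})$ stays away from zero. Hence $\gamma=0$. Now \eqref{zero} gives $f=(f_\infty/h_\infty)h$, and evaluating at $\emptyset$ shows that $f=0$.

Suppose next that $k\neq0$, and let $(f,0)\in\cS_k$. In the equation $f=L_{ik}f$ at $S_K$, we bound the terms with $a\neq\be$ by Lemma~\ref{lem:max}, and use $Lh=h$. The result is
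$$
\big|f(S_K)-e^{ik\cdot\be}w(S_K,\be)f(S_{K+1})\big|\leq\frac{|f_\infty|}{h_\infty}\big(h(S_K)-w(S_K,\be)h(S_{K+1})\big)\,.
$$
In the limit, $|f_\infty|\,|1-e^{ik\cdot\be}w_\infty|\leq|f_\infty|(1-w_\infty)$. This forces $f_\infty=0$, and so $f=0$. Thus an element of $\cS_k$ is determined by its second component, and $\dim\cS_k\leq1$.

Finally, apply Lemma~\ref{lem:compact} to $(g,1)/(\|g\|_{X_2}+1)$ at $p=ik$. Since $\hat G(ik)\geq c$, we obtain a non-zero $(f_0,\gamma_0)\in\cS_k$ with $|f_0(\emptyset)|\geq c|\gamma_0|$. By the preceding paragraph $\gamma_0\neq0$. So $\cS_k$ is spanned by an element that does not vanish at $\emptyset$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
Let $u=|f|-th$ with $t>|f_\infty|/h_\infty$. Then $u\leq Lu$, and hence $u_+\leq Lu_+$. The functions $\Theta_n=L^nu_+-u_+$ are thus non-negative and increase with $n$. They satisfy
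\begin{equation}\label{min}
\Theta_n\geq L^nu_+-(L^nu)_+=\min\{L^nu_+,L^nu_-\}\,,
\end{equation}
and by \eqref{abel}, for each fixed $n$,
\begin{equation}\label{small}
\E_\alpha\Theta_n\leq(\alpha^{-n}-1)\,\E_\alpha u_+\to0\qquad(\alpha\uparrow1)\,.
\end{equation}
We shall show that a typical walk can be cut shortly before its end and continued to a defect where $u$ is negative. By \eqref{min} and \eqref{small}, $u_+$ must then be small on average.

Let $\varphi$ be the sum of the functions appearing in \eqref{limit} for $f$ and for $h$. There are $\eta>0$ and $K_0$ such that
\begin{equation}\label{target}
u(D+S_K)\leq-\eta\,,\quad h(D+S_K)\geq\eta\qquad\text{if }K\geq K_0\,,\ \sum_{z\in V(D)}\varphi(z)\leq2\eta\,.
\end{equation}
Given integers $R$, $M$ and $K$, let $Q=[-R,R]^d\cap\Z^d$ and $y_*=(R+K)\be$. Write a walk ending at the origin as $\omega=\omega'\omega''$, where $\omega'$ ends at the first visit to $Q$. Call $\omega$ \emph{good} if
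$$
\omega\text{ avoids }\{j\be:j>R\}\,,\qquad|\omega''|\leq M\,,\qquad\sum_{y\in V([\omega])}\varphi(y-y_*)\leq\eta\,.
$$
By \eqref{visit}, the probability that $\omega$ is not good is at most
$$
C\sum_{j>R}G(j\be)+\frac{C|Q|}M+\frac C\eta\sum_yG(y)\varphi(y-y_*)\,.
$$
This can be made arbitrarily small, uniformly in $\alpha$, by choosing $R$, $M$ and $K$ large in this order; recall that $G,\varphi\in\ell^2$. We also require that $K\geq\max\{K_0,M\}$, and that the sum of $\varphi(y-y_*)$ over all $y$ within distance one of $Q$ is at most $\eta$. Constants $c',C'$ may depend on these choices, but not on $\alpha$.

Let $\omega$ be good. Continue $\omega'$ by the walk $\zeta$ that follows a shortest path in $Q$ to $R\be$ and then makes $K$ steps $\be$. Its length $n$ satisfies $M\leq n\leq n_*:=K+2dR$. Every point of $\zeta$ is visited only once by $\omega'\zeta$, so $\rho_{[\omega']}(\zeta)\geq c'$ by Lemma~\ref{lem:walk}(iii). Moreover $[\omega'\zeta]=D+S_K$ with $D$ as in \eqref{target}. Hence
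$$
L^nu_-([\omega'])\geq c'\,,\qquad h([\omega'])=L^nh([\omega'])\geq c'\,.
$$
We also have $\rho_{[\omega']}(\omega'')\leq C'$, and
$$
\rho_{[\omega']}(\omega'')\,u_+([\omega])\leq L^{|\omega''|}u_+([\omega'])\leq L^nu_+([\omega'])\,.
$$
With \eqref{min}, these bounds give
$$
\rho_{[\omega']}(\omega'')\min\{u_+([\omega]),1\}\leq C'\Theta_{n_*}([\omega'])\,,\qquad\rho_{[\omega']}(\omega'')\leq C'h([\omega'])\,.
$$
For each $\omega'$ there are at most $C'$ choices of $\omega''$. Summing over good walks, we find
\begin{equation}\label{good}
\E_\alpha\big[1_{\rm good}\min\{u_+,1\}\big]\leq C'\,\E_\alpha\Theta_{n_*}\,,\qquad\mathbb P_\alpha({\rm good})\leq C'\,\E_\alpha h=\frac{C'}{(1-\alpha)Z_\alpha}\,.
\end{equation}

The second inequality, for one choice of $R,M,K$ with $\mathbb P_\alpha({\rm good})\geq1/2$, shows that $(1-\alpha)Z_\alpha$ is bounded. The first inequality and \eqref{small} show that $\E_\alpha\min\{u_+,1\}\to0$. To remove the truncation, split an $\ell^2$ majorant of $f$ into a finitely supported part and a part $\psi$ of small norm. Then $u_+\leq C_\psi\min\{u_+,1\}+\psi\{\,\cdot\,\}$, and the last term has expectation at most $C\|\psi\|_{\ell^2}$. Hence $\E_\alpha u_+\to0$.

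Now fix $\omega$, and restrict the sum defining $\E_\alpha u_+$ to walks that begin with $\omega$. Since $L^nu_+\geq u_+$,
$$
\alpha^{|\omega|}\rho(\omega)\,u_+([\omega])\leq(1-\alpha)Z_\alpha\,\E_\alpha u_+\to0\,.
$$
Thus $u([\omega])\leq0$ if $\rho(\omega)>0$. Letting $t\downarrow|f_\infty|/h_\infty$ completes the proof.
\end{proof}

\appendix
\section{Technical lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
For the Ising model, a defect is a finite set $\mathcal E$ of edges whose couplings are set to zero. Addition is union, and $V$ is the set of endpoints.

For the $\varphi^4$ model, let $\pi(u)=e^{-\lambda u^2-\mu u}$ and $I\pi(u)=\frac12\int_u^\infty\pi$. A defect is a triple $(\mathcal E,n,l)$, where $n,l:\Z^d\to\{0,1,2,\dots\}$ have finite support. The edges in $\mathcal E$ are removed, and the spin at $z$ is given the density $\pi_z(\sigma^2)$, where $\pi_z(u)=(I^{n_z}\pi)(u+l_z)$. Addition is union in $\mathcal E$ and addition in $n$ and $l$. The set $V$ consists of the endpoints of $\mathcal E$ and the supports of $n$ and $l$. The map $I$ preserves log-concavity, and $I\pi_z/\pi_z$ is decreasing when $\pi_z$ is log-concave. Hence each $\pi_z$ is log-concave and $\pi_z/\pi$ is decreasing.

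We use two correlation inequalities, valid for arbitrary ferromagnetic couplings. Griffiths' inequalities state that products of single-spin functions, each even or odd and non-negative and increasing on $[0,\infty)$, have non-negative expectations and covariances. The Gaussian inequality states that
\begin{equation}\label{gauss}
\langle\sigma_{x_1}\cdots\sigma_{x_{2j}}\rangle\leq\sum_{i\geq2}\langle\sigma_{x_1}\sigma_{x_i}\rangle\Big\langle\prod_{i'\neq1,i}\sigma_{x_{i'}}\Big\rangle\,.
\end{equation}
It holds for Ising spins \cite{New}, and for single-spin densities that are log-concave functions of $\sigma^2$ \cite[Chapter 12]{FFS}.

By Griffiths' inequalities, defects lower the expectations of the products just described. These expectations increase with the volume and with $\beta$, so their infinite volume limits exist and are left-continuous in $\beta$. The identities below are derived in finite volume and pass to the limit. The bounds on $\langle\sigma_0\,\cdot\,\rangle_D$ in (i) now follow from \eqref{gauss}. To get $\hat G(ik)\geq c$, condition on the spins of one sublattice. The other spins become independent, and their conditional variances have expectation at least $c$, because $G(0)\leq C$. Doing this for both sublattices gives $\langle|\sum_xf_x\sigma_x|^2\rangle\geq c\sum_x|f_x|^2$.

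\emph{The step identity.} For the Ising model, order the unit vectors and let $\Delta_a=\{\{0,b\}:b\leq a\}$. Put $t=\tanh\beta$. If $\{0,a\}\notin D$, and $D'$ is obtained from $D$ by adding this edge, then
$$
\langle\sigma_0F\rangle_D=\frac{\langle\sigma_0F\rangle_{D'}+t\langle\sigma_aF\rangle_{D'}}{1+t\langle\sigma_0\sigma_a\rangle_{D'}}\,.
$$
Removing the edges at the origin one after the other gives \eqref{step}, with
$$
w(D,a)=t\,1_{\{0,a\}\notin D}\prod_{b\leq a,\ \{0,b\}\notin D}\big(1+t\langle\sigma_0\sigma_b\rangle_{D+\Delta_b}\big)^{-1}\,.
$$
The function $s(D)\geq4^{-d}$ is the same product without the restriction $b\leq a$. The remainder $s_F(D)$ is $s(D)$ times the expectation of $\sigma_0F$ after all edges at the origin have been removed as well.

For the $\varphi^4$ model, $\Delta_a=\Delta$ increases $n_0$ by one. Since $\sigma\pi_0(\sigma^2)=-\partial_\sigma(I\pi_0)(\sigma^2)$, an integration by parts gives \eqref{step}, with
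$$
s(D)=\langle\varkappa(\sigma_0^2)\rangle_D\,,\quad w(D,a)=\beta s(D)1_{\{0,a\}\notin\mathcal E}\,,\quad s_F(D)=s(D)\langle\partial_{\sigma_0}F\rangle_{D+\Delta}\,,
$$
where $\varkappa=I\pi_0/\pi_0$. As $\pi_0/\pi$ is decreasing, $\varkappa\leq I\pi(0)/\pi(0)$ and $\pi_0'/\pi_0\leq|\mu|$. Hence $\varkappa'=-\frac12-\varkappa\pi_0'/\pi_0$ lies in $[-C,0]$. By Griffiths' inequalities, the covariances satisfy
\begin{equation}\label{cov}
0\leq-\langle\varkappa(\sigma_0^2);\sigma_x\sigma_y\rangle_D\leq C\langle\sigma_0^2;\sigma_x\sigma_y\rangle_D\leq C\langle\sigma_0\sigma_x\rangle_D\langle\sigma_0\sigma_y\rangle_D\,,
\end{equation}
where the last step is \eqref{gauss}. If $\pi_0=\pi$, then $s(D)\geq c$, because $\langle\sigma_0^2\rangle_D\leq C$. For both models, (iii) and the bound $w\leq Cs$ can be read off from these formulas.

\emph{Moving a source.} If the edge $\{0,a\}$ is present and the single-spin measure at $0$ is unchanged, then
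\begin{equation}\label{move}
\langle\sigma_0\sigma_y\rangle_D\geq c\,\langle\sigma_a\sigma_y\rangle_D\,.
\end{equation}
For the Ising model this follows from Griffiths' inequalities. For $\varphi^4$ it follows from
$$
\langle\sigma_0\sigma_y\rangle_D\geq\beta\langle\varkappa(\sigma_0^2)\sigma_a\sigma_y\rangle_D\geq\beta s(D)\langle\sigma_a\sigma_y\rangle_D-C\langle\sigma_0\sigma_y\rangle_D\,,
$$
where we used \eqref{step} and \eqref{cov}. Together with $G(0)\geq s(\emptyset)\geq c$, this completes (i).

\emph{Quasi-locality.} Let $Y$ be an even monomial, or $\varkappa(\sigma_0^2)$. By \eqref{gauss} and \eqref{cov}, $|\langle Y;\sigma_z\sigma_{z+a}\rangle|\leq C_YG(z)^2$ in the presence of any defect, also when further couplings are lowered. Switching off all edges that touch $V(D')$ thus changes each of $\langle Y\rangle_D$ and $\langle Y\rangle_{D+D'}$ by at most $C_Y\sum_{z\in V(D')}G(z)^2$. If $V(D')$ misses the support of $Y$, the two resulting expectations agree.

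This proves the required bound for $w$ and $s_F$ when $V(D')$ stays at distance at least two from the origin and from the support of $F$. Otherwise the bound is trivial, since $w$ and $s_F$ are bounded and $\sum_{z\in V(D')}G(z)^2\geq c_F$. This completes (ii).

\emph{Straight walks.} Let $x=R\be$ with $R\geq2$, and switch off all edges that touch $V(S_K)$. By Griffiths' inequalities and \eqref{gauss},
$$
\sum_y\langle\sigma_x\sigma_y\rangle_{S_K}\geq\hat G(0)\Big(1-C\sum_{z\in V(S_K)}G(x-z)\Big)\geq\hat G(0)(1-CR^{3-d})\,.
$$
Fix $R$ large. Applying translates of \eqref{move} along the segment from $0$ to $x$ gives (iv).

\emph{Totality.} Let $\Lambda\subset\{x_1\leq0\}$ be a box and $x\in\Lambda$. For the Ising model consider the functions $\sigma_xW$, where $W=\prod_{\{y,z\}\in\mathcal E}e^{-\beta\sigma_y\sigma_z}$ and $\mathcal E$ is a set of edges in $\Lambda$. They span the odd functions of the spins in $\Lambda$, because products of edge variables give all even monomials.

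For $\varphi^4$ we include in $W$ the factor $\prod_{z\in\Lambda}e^{-2\lambda l_z\sigma_z^2}$, with integers $l_z\geq l_*$ and $l_*$ so large that $\sigma_xW$ is bounded. Suppose an odd $L^2$ function of the spins in $\Lambda$ is orthogonal to all these $\sigma_xW$. By the Stone--Weierstrass theorem, it is also orthogonal to them conditionally on $(|\sigma_z|)_{z\in\Lambda}$. The Ising argument, applied to the signs, shows that it vanishes.

In both models $\langle\sigma_xW\,\cdot\,\rangle/\langle W\rangle=\langle\sigma_x\,\cdot\,\rangle_D$ for a defect $D$. Polynomials are dense in $L^2$, by the moment bounds from \eqref{gauss}, and the natural map from $L^2$ to $\cH$ is a contraction. The vectors $\theta(\sigma_xW)/\langle W\rangle$ therefore have the properties stated in (v).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bounds}]
The bound on $L_p$ follows by translating a majorant of $f$. For $B_p$, let $|f|\leq\psi\{\,\cdot\,\}$ and $y=x(\zeta)$. By \eqref{shift} and quasi-locality,
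\begin{equation}\label{vertex}
|w(D\zeta,a)-w([\zeta],a)|\leq C\sum_{z\in V(D)}G(z-y)^2\,.
\end{equation}
This already gives the bound on $B_p^{\leq N}$. Every point of $V([\zeta a])\cup\{0\}$ lies within distance two of $u-y$ for some point $u$ of $\zeta$. With $\bar\psi(x)=\sum_{|b|\leq2}\psi(b-x)$, we thus have
$$
|f([\zeta a])|\leq C\sum_{\zeta=\zeta'\zeta''}e^{\kappa(u_1-y_1)^+}\bar\psi(y-u)\,,\qquad u=x(\zeta')\,.
$$
We sum over $\zeta''$ and then over $\zeta'$, using \eqref{walks}, and obtain
$$
|B_pf(D)|\leq C\sum_{z\in V(D)}\sum_{u,y}G(z-y)^2G(u)G(y-u)\,e^{\epsilon y_1+\kappa(u_1-y_1)^+}\bar\psi(y-u)\,.
$$
For admissible $(\kappa,p)$, the exponent can be distributed over the factors $G$:
\begin{align*}
\epsilon y_1+\kappa(u_1-y_1)^+&\leq q|y_1|+\kappa\max\{u_1,y_1\}\\
&\leq\kappa y_1^++q\big(|y_1|+2(u_1-y_1^+)^+\big)\\
&\leq\kappa z_1^++2q|z_1-y_1|+q|u_1|+q|y_1-u_1|\,.
\end{align*}
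Hence $|B_pf(D)|\leq\sum_{z\in V(D)}e^{\kappa z_1^+}\psi'(z)$, with
\begin{equation}\label{major}
\psi'=C\,G_q^2*G_q*(G_q\bar\psi)\,.
\end{equation}
By the inequalities of H\"older and Young, $\|\psi'\|_{\ell^r}\leq C\|G_q\|_{\ell^2}^4\|\psi\|_{\ell^r}$. In the same way, $\epsilon y_1\leq\kappa z_1^++2q|z_1-y_1|+q|y_1|$ shows that $A_pv$ has the majorant $C\,G_q^2*G_q\in\ell^2$.

If $|\zeta|>N$, one of $\zeta'$ and $\zeta''$ has length at least $N/2$. By \eqref{walks}, one of the last two factors $G_q$ in \eqref{major} can then be replaced by $e^{q|x_1|}\min\{G,N^{-1}\}$. The same replacement applies to the last factor in the majorant of $A_pv$. This proves (i).

For (iii), let $\varphi_N$ be the sum of the majorants of the two tails. Then $\varphi_N\to0$ in $\ell^2$, and $\varphi_N\leq\varphi:=C\,G*(G^2+G^2*(G\bar\psi))$. This is the convolution of $G$ with an $\ell^1$ function. It is summable along lines, since the sums of $G$ along lines parallel to an axis are uniformly bounded by \eqref{ir}.

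For (ii), a derivative of order $j$ produces a factor of at most $C(1+|u|)^j+C(1+|y-u|)^j$. It therefore replaces one of the last two factors $G_q$ in \eqref{major} by $(1+|x|)^jG_q$. By \eqref{half} and $d\geq5$, this function is bounded in $\ell^{r_j}$ for $j\leq3$. Since $1/r_j=1/2-j/6$, we have
$$
\frac1{r_j}+\frac12+\frac1{r_l}-1=\frac1{r_{j+l}}\,,
$$
and the inequalities of H\"older and Young give the claim for $B_p$. The derivatives of $A_ps$ have the majorant $C\,G_q^2*((1+|x|)^jG_q)\in\ell^{r_j}$, and those of $L_p$ are bounded like $L_p$ itself.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M. Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II}, Commun. Math. Phys. \textbf{86} (1982), 1--48.

\bibitem{ABF} M. Aizenman, D. J. Barsky, R. Fern\'andez, \emph{The phase transition in a general class of Ising-type models is sharp}, J. Stat. Phys. \textbf{47} (1987), 343--374.

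\bibitem{AD} M. Aizenman, H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. \textbf{194} (2021), 163--235.

\bibitem{Bar} J. Barrat, \emph{Screening mass of the critical 3d Ising model from thermal bootstrap}, arXiv:2612.00158.

\bibitem{BF} J. Bricmont, J. Fr\"ohlich, \emph{Statistical mechanical methods in particle structure analysis of lattice field theories. II}, Commun. Math. Phys. \textbf{98} (1985), 553--578.

\bibitem{BFS} D. Brydges, J. Fr\"ohlich, T. Spencer, \emph{The random walk representation of classical spin systems and correlation inequalities}, Commun. Math. Phys. \textbf{83} (1982), 123--150.

\bibitem{BHH} D. Brydges, T. Helmuth, M. Holmes, \emph{The continuous-time lace expansion}, Comm. Pure Appl. Math. \textbf{74} (2021), 2251--2309.

\bibitem{BS} D. Brydges, T. Spencer, \emph{Self-avoiding walk in 5 or more dimensions}, Commun. Math. Phys. \textbf{97} (1985), 125--148.

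\bibitem{CIV} M. Campanino, D. Ioffe, Y. Velenik, \emph{Ornstein--Zernike theory for finite range Ising models above $T_c$}, Probab. Theory Related Fields \textbf{125} (2003), 305--349.

\bibitem{DP} H. Duminil-Copin, R. Panis, \emph{New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions}, Commun. Math. Phys. \textbf{406} (2025), 56.

\bibitem{Fel} J. Feldman, \emph{On the absence of bound states in the $\lambda\varphi^4_2$ quantum field model without symmetry breaking}, Can. J. Phys. \textbf{52} (1974), 1583--1587.

\bibitem{FFS} R. Fern\'andez, J. Fr\"ohlich, A. D. Sokal, \emph{Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory}, Springer (1992).

\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Commun. Math. Phys. \textbf{50} (1976), 79--95.

\bibitem{GJ1} J. Glimm, A. Jaffe, \emph{Three-particle structure of $\varphi^4$ interactions and the scaling limit}, Phys. Rev. D \textbf{11} (1975), 2816--2827.

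\bibitem{GJ2} J. Glimm, A. Jaffe, \emph{Particles and scaling for lattice fields and Ising models}, Commun. Math. Phys. \textbf{51} (1976), 1--13.

\bibitem{HH} R. van der Hofstad, M. Holmes, \emph{An expansion for self-interacting random walks}, Braz. J. Probab. Stat. \textbf{26} (2012), 1--55.

\bibitem{LS} Y. Liu, G. Slade, \emph{Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation}, arXiv:2605.15545.

\bibitem{MMS} A. Messager, S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. \textbf{17} (1977), 245--262.

\bibitem{MS} R. A. Minlos, Ya. G. Sinai, \emph{Spectra of stochastic operators arising in lattice models of a gas}, Theor. Math. Phys. \textbf{2} (1970), 167--176.

\bibitem{New} C. M. Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete \textbf{33} (1975), 75--93.

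\bibitem{PL} P. J. Paes-Leme, \emph{Ornstein--Zernike and analyticity properties for classical lattice spin systems}, Ann. Physics \textbf{115} (1978), 367--387.

\bibitem{Sak} A. Sakai, \emph{Lace expansion for the Ising model}, Commun. Math. Phys. \textbf{272} (2007), 283--344.

\bibitem{Sok} A. D. Sokal, \emph{An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$}, Ann. Inst. H. Poincar\'e A \textbf{37} (1982), 317--398.

\bibitem{Spe} T. Spencer, \emph{The absence of even bound states for $\lambda(\varphi^4)_2$}, Commun. Math. Phys. \textbf{39} (1974), 77--79.

\end{thebibliography}

\end{document}
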